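# An Action for the Double Copy of Maximal Supersymmetry to All Orders

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a local, Lorentz invariant and gauge invariant action for the double copy of maximal super Yang-Mills theory, to all orders in fields and including fermions and Ramond-Ramond fields. It has finitely many fields, at most two derivatives and 32 supersymmetries. Its tree amplitudes are those of type IIA or IIB supergravity in $D=10$, and of $\mathcal N=8$ supergravity in $D=4$, where $SU(4)\times SU(4)$ is manifest. The kinematic algebra is encoded in forms on the moduli space of metric trees, which exist because supersymmetry removes the only obstruction. The gravity vertices are integrals of products of two such forms. The Ramond-Ramond sector is described by democratic potentials, half of whose modes decouple as a free field.

## 1 Introduction

Maximal super Yang-Mills theory (SYM) [1] and maximal supergravity [2] are related by the double copy. The tree amplitudes of SYM are sums over cubic graphs whose kinematic numerators obey the Jacobi relations of the color factors. Substituting a second set of numerators for the color factors gives the amplitudes of $\mathcal N=8$ supergravity in $D=4$, or of type II supergravity in $D=10$ [3–5]. One would like to derive this relation for local, gauge invariant actions.

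Homotopy algebras provide a framework for this problem. The color-stripped gauge theory is a $C_\infty$ algebra $\mathcal K$. It carries an operator $b$ that generates a larger kinematic algebra, Reiterer's $\mathrm{BV}_\infty^\Box$ algebra [6]. For pure Yang-Mills theory this structure yields double field theory to quartic order [7]. Double copy actions are also known in gauge-fixed form, with a growing number of auxiliary fields [5, 8], and for theories with a strict kinematic algebra [9, 10].

Bonezzi, Casale and Hohm extended the gauge invariant construction to maximal supersymmetry, to cubic order, in $D=4$ [11] and $D=10$ [12]. Their formulation is non-Lagrangian, and they list an all-order extension and an action principle as open problems. Borsten, Jalali Farahani, Jurčo, Kim, Saemann and Wolf recently reached all orders for the field equations [13]. They find that $D=10$ SYM carries a local $\mathrm{BV}_\infty^\Box$ algebra whose derived double copy is type IIB supergravity together with certain zero modes. That double copy has infinitely many auxiliary fields, and $b^2=0$ holds only up to homotopy. The inner product is not treated, so there is no action.

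The goal of this paper is to construct the action. We build a kinematic algebra that has $b^2=0$ exactly and is compatible with the inner product, Lorentz symmetry and all sixteen supercharges. It consists of forms $\Omega_n$ on the space of metric trees with $n$ legs. In terms of a field $\Psi$ in the product of two copies of $\mathcal K$, the action is the formal power series

$$
S[\Psi]=\tfrac12\langle\Psi,\mathbb Q\,\Phi\rangle+\sum_{n\ge3}\frac1{n!}\langle\Phi,\mu_{n-1}(\Phi,\dots,\Phi)\rangle,\qquad \Phi=b^-\Psi,\qquad \mu_{n-1}=\int\Omega_n\boxtimes\widetilde\Omega_n . \tag{1.1}
$$

Our main result is that this action exists in $D=10$ and $D=4$ and has the following properties.

1. It is local and Lorentz invariant, with finitely many fields and at most two derivatives.
2. It is gauge invariant and has 32 global supersymmetries. These close on $\Phi$ into translations, up to gauge transformations and field equations.
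3. Its field equations are those of an $L_\infty$ algebra on $\ker b^-$ that extends the double copy of [11, 12] to all orders.
4. Its only modes besides $\Phi$ form a free Ramond-Ramond (R-R) bispinor, which can be set to zero.
5. Its tree amplitudes are those of type II or $\mathcal N=8$ supergravity at every multiplicity.

We identify the theory with supergravity through its free equations and its tree amplitudes. We do not construct an off-shell field redefinition to the textbook variables.

Several ingredients are borrowed. Vertices defined as integrals over moduli space come from closed string field theory [14]. Metric trees appear in the Boardman-Vogt construction [15], and our forms are a polynomial version of tropical superforms [16]. Twisted forms were related to kinematic Jacobi identities by Mizera [17]. The variable $\Psi$ is analogous to the potential in Kodaira-Spencer theory [18]. Chiral fields are accompanied by a decoupled free field in the actions of Sen [19] and Witten [20], and [13] notes a structure like Sen's in the free double copy.

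Section 2 constructs the kinematic algebra. Section 3 derives the double copy and its action, and section 4 relates it to supergravity. We conclude in section 5. The appendices contain the two cohomology computations on which the construction rests.

## 2 Homotopy Algebra of Maximal Super Yang-Mills

We work in $D=10$. The $\mathcal N=4$ theory follows by taking the fields to be independent of six coordinates. Signs follow the Koszul rule for the total parity, which is degree plus fermion number, and $[\,,\,]$ is the graded commutator.

### 2.1 Kinematic Complex and Global Supersymmetry

The complex $\mathcal K$ has the following components.

| degree | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| components | $\Lambda$ | $A_\mu,\ \varphi,\ \chi$ | $E_\mu,\ E,\ \mathcal E$ | $N$ |
| dimensions | $0$ | $1,\ 2,\ \frac32$ | $3,\ 2,\ \frac52$ | $4$ |

Ghost number is one minus the degree, and a derivative has dimension one. We keep the auxiliary scalar $\varphi$ of [11], but not the redundant fermionic equations. The inner product is

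$$
\langle x,x'\rangle=\int dx\,\big(A^\mu E'_\mu+\varphi E'-\chi\mathcal E'-\Lambda N'\big)+(x\leftrightarrow x').
$$

Let $\mathsf D=\gamma^\mu\partial_\mu$. Let $\epsilon$ be a constant commuting Majorana-Weyl spinor of degree one and dimension $-\frac12$, and put $v^\mu=\epsilon\gamma^\mu\epsilon$. We define four operators by listing the components of their images:

$$
\begin{aligned}
Q:\ & A_\mu=\partial_\mu\Lambda,\quad \varphi=\Box\Lambda,\quad E=\partial\!\cdot\!A-\varphi,\quad E_\mu=\Box A_\mu-\partial_\mu\varphi,\\
&\mathcal E=\mathsf D\chi,\quad N=\Box E-\partial^\mu E_\mu,\\
b:\ & \Lambda=\varphi,\quad A_\mu=E_\mu,\quad \chi=\mathsf D\mathcal E,\quad E=N,\\
\rho:\ & A_\mu=\epsilon\gamma_\mu\chi,\quad \chi=(\varphi-\gamma^\mu\gamma^\nu\partial_\mu A_\nu)\epsilon,\quad E=-\epsilon\mathcal E,\\
&E_\mu=-\epsilon\gamma_\mu\mathsf D\mathcal E,\quad \mathcal E=E_\mu\gamma^\mu\epsilon,\\
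\sigma:\ & \Lambda=v\!\cdot\!A,\quad A_\mu=v_\mu E,\quad \varphi=-v^\mu E_\mu,\quad \chi=\tfrac12v_\mu\gamma^\mu\mathcal E,\quad E_\mu=-v_\mu N .
\end{aligned}\tag{2.1}
$$

The sum $Q_\epsilon=Q+\rho+\sigma$ obeys

$$
Q_\epsilon^2=v\cdot\partial,\qquad [Q_\epsilon,b]=\Box,\qquad b^2=0,\tag{2.2}
$$

$$
\langle Q_\epsilon x,y\rangle=-(-1)^x\langle x,Q_\epsilon y\rangle,\qquad \langle bx,y\rangle=(-1)^x\langle x,by\rangle .\tag{2.3}
$$

These relations follow by substitution, using the Fierz identity $2\gamma^\mu\epsilon\,(\epsilon\gamma_\mu\psi)=-v_\mu\gamma^\mu\psi$ and its consequences $v_\mu\gamma^\mu\epsilon=0$ and $v^2=0$. For example, $\rho^2$ produces

$$
v\!\cdot\!\partial A_\mu-\partial_\mu(v\!\cdot\!A)-v_\mu(\partial\!\cdot\!A-\varphi),\qquad v\!\cdot\!\partial\chi-\tfrac12v_\mu\gamma^\mu\mathsf D\chi ,
$$

and $[Q,\sigma]$ cancels everything but the translations.

For the interactions we use the BV action of SYM extended by the supersymmetry ghost $\epsilon$. It obeys the master equation up to the translation along $v$ [21]. To match it with (2.1), set $\varphi'=\varphi-\partial\cdot A$ and $E'_\mu=E_\mu-\partial_\mu E$. In these variables let $u$ be the operator with image $\chi=\epsilon E$, $\varphi'=\epsilon\mathcal E$. It is even and skew, with $u^2=0$.

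The operator $e^uQ_\epsilon e^{-u}$ is the direct sum of the standard linearized operator and a decoupled pair, on which it acts by $E=-\varphi'$ and $\varphi'=-v\cdot\partial E$. Transporting the standard vertices with $e^{-u}$ therefore gives cyclic brackets $B_2,B_3$ on $\mathcal K\otimes\mathfrak g[1]$, for any metric Lie algebra $\mathfrak g$. They satisfy

$$
[Q_\epsilon,B_k]+\sum_{\substack{i+j=k+1\\ i,j\ge2}}B_i\circ B_j=0,\qquad k\ge2,\tag{2.4}
$$

where the sum includes all distributions of the arguments. At orders $\epsilon^0$, $\epsilon^1$ and $\epsilon^2$, this expresses gauge invariance, supersymmetry and closure.

### 2.2 Local Vertices

Let $\mathcal L(n)$ be the space of maps $\mathcal K^{\otimes(n-1)}\to\mathcal K$ given by differential operators with constant coefficients, depending polynomially on $\epsilon$. The inner product turns such a map into a local functional with $n$ legs. Thus $S_n$ acts on $\mathcal L(n)$, and composition sews two functionals along a leg.

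A map of degree $k$ is a functional of ghost number $k+n-3$. Its dimension is that of its integrand, and the SYM vertices have dimension four.

Let $p_i$ denote the derivative on leg $i$, so that $\sum_ip_i=0$. By translation invariance, $[Q_\epsilon,\,\cdot\,]$ is a differential on $\mathcal L(n)$, which we again call $Q_\epsilon$. Put $b_if=b\circ f$ on the output leg and $b_if=(-1)^ff\circ_ib$ on an input leg. Then $[Q_\epsilon,b_i]=p_i^2$, and $b_i$ raises the dimension by two. When legs $\bullet$ and $\bullet'$ are sewn, $b_\bullet$ and $b_{\bullet'}$ give the same result.

Appendix B proves that for $n\ge4$

$$
H^g(\mathcal L(n),Q_\epsilon)=0\ \text{ for ghost number } g<0,\qquad H^0(\mathcal L(n),Q_\epsilon)=0\ \text{ in dimension }6.\tag{2.5}
$$

### 2.3 Forms on the Space of Trees

Consider trees $T$ with $n$ labelled legs and vertices of valence at least three. Each internal edge $e$ has a length $t_e\in[0,1]$. The tree without internal edges is called the origin.

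On a trivalent tree, assign an odd variable $\theta_e$ of degree one to each internal edge and each leg. Let $\eta_{ij}$ be the sum of the $\theta_e$ along the path from leg $i$ to leg $j$. For a general $T$, let $\mathcal F(T)$ be the algebra generated by the $\eta_{ij}$, where two expressions are identified if they agree on all trivalent refinements of $T$. For each edge or leg $e$ of $T$, the derivation $\iota_e=\partial/\partial\theta_e$ acts on $\mathcal F(T)$. Indeed $\iota_e\eta_{ij}$ is one if $e$ separates $i$ from $j$, and zero otherwise.

A *form* $\alpha$ assigns to each $T$ a polynomial differential form $\alpha_T$ in the $t_e$, with coefficients in $\mathcal F(T)$. Its pullback to $t_e=0$ must be the image of $\alpha_{T/e}$. The differential $d$ acts on the $t_e$ only.

A form is *basic* if $\iota_i\alpha=0$ for all legs $i$. It is *relative* if it is basic and its pullback to every face $t_e=1$ vanishes. Basic forms have $\theta$-degree at most $n-3$.

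We define $\int\alpha$ by taking the coefficient of $\prod_e dt_e\,\theta_e$ on each trivalent tree, with the leg variables set to zero, integrating over the lengths and summing over trees. For basic forms Stokes' theorem reads

$$
\int d\alpha=\sum_{I|J}\int_{t_e=1}\iota_e\alpha ,\tag{2.6}
$$

where $e$ is the edge that splits the legs into $I$ and $J$.

To see that the faces $t_e=0$ cancel, consider a tree with one quartic vertex and its three resolutions $s,t,u$. Evaluating on the $\eta_{ij}$ shows that $\iota_s+\iota_t+\iota_u$ is the sum of the $\iota_f$ over the four lines $f$ at this vertex. If $f$ is a leg, $\iota_f$ vanishes on $\alpha$. If $f$ is internal, the integral has already removed $\theta_f$. Hence the three contributions sum to zero.

Appendix A establishes three further facts.

- **(T1)** Compatible basic data on the faces $t_e=1$ extend to a basic form.
- **(T2)** In each $\theta$-degree, the $d$-cohomology of relative forms is concentrated in $dt$-degree $n-3$. In $\theta$-degree zero it is dual, by integration, to the constant basic forms of $\theta$-degree $n-3$. These are exactly the families of numbers on trivalent trees that obey the Jacobi relations.
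- **(T3)** Cutting an edge $e$ of $T$ gives trees $T'$ and $T''$ with new legs $\bullet$ and $\bullet'$. The substitution $\theta_e=\theta_\bullet+\theta_{\bullet'}$ identifies $\mathcal F(T)$ with the kernel of $\iota_\bullet-\iota_{\bullet'}$ in $\mathcal F(T')\otimes\mathcal F(T'')$.

Color factors are an example of (T2). Let $c_3$ be the bracket of $\mathfrak g$, viewed as an odd symmetric map on $\mathfrak g[1]$. Define basic forms $c_n$ on trivalent trees by $\iota_ec_T=c_{T'}\circ c_{T''}$. By the Jacobi identity, each $c_n$ is a constant form.

Color stripping is then the statement $B_{n-1}=\int s_n\,c_n$. Here $s_n$ is an $S_n$-invariant relative class of $\theta$-degree zero with values in $\mathcal L(n)$, independent of $\mathfrak g$. The class $s_3=m_2+\rho_2+\cdots$ contains the $C_\infty$ product and the nonlinear supersymmetry, $s_4$ is the quartic vertex, and $s_n=0$ for $n\ge5$. The color factors of $\mathfrak{gl}(N)$ span all solutions of the Jacobi relations when $N$ is large. A class of $\theta$-degree zero therefore vanishes if its integral against every $c_n$ does.

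Finally, we introduce the constant form

$$
\omega=-\sum_{i<j}p_i\cdot p_j\;\eta_{ij}.\tag{2.7}
$$

On a trivalent tree $\omega=\sum_eP_e^2\theta_e$, where $P_e$ is the momentum through $e$ and legs are included. In particular $\iota_i\omega=p_i^2$, and $\omega$ is additive under the cutting in (T3).

### 2.4 Kinematic Algebra to All Orders

The following forms take the place of the $\mathrm{BV}_\infty^\Box$ structure maps.

**Theorem 1.** *For every $n\ge3$ there is a form $\Omega_n$ with values in $\mathcal L(n)$, of total degree zero and invariant under $S_n$ and Lorentz transformations. Its component of $\theta$-degree $r$ has dimension $4+2r$, and*

$$
(d+Q_\epsilon+\omega)\,\Omega_n=0,\qquad \iota_i\Omega_n=b_i\Omega_n,\tag{2.8}
$$

$$
\Omega_n\big|_{t_e=1}=\Omega_{I\bullet}\circ\Omega_{J\bullet'},\qquad \int\Omega_n\,c_n=B_{n-1}.\tag{2.9}
$$

*Proof.* Let $a_i$ be the average of $\frac12(\eta_{ij}+\eta_{ik}-\eta_{jk})$ over distinct $j,k\ne i$, so that $\iota_ja_i=\delta_{ij}$. The solutions of the second equation in (2.8) are

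$$
\Omega_n=\exp\Big(\sum_ia_ib_i\Big)Y,\qquad Y\ \text{basic}.
$$

The first equation becomes $\nabla Y=0$, where

$$
\nabla=d+Q_\epsilon+\omega',\qquad \omega'=\omega-\sum_ip_i^2a_i .
$$

The form $\omega'$ is basic and has $\theta$-degree one. For $n=3$ it vanishes, and we take $Y=s_3$.

Now let $n\ge4$ and assume that the forms with fewer legs exist. At fixed dimension and degree, $\mathcal L(n)$ is a finite-dimensional representation of the Lorentz group and of $S_n$. Each choice below can therefore be projected onto its invariant part.

*Boundary values.* The sewn form in (2.9) is annihilated by $\iota_\bullet-\iota_{\bullet'}$, since this operator acts on it as $b_\bullet-b_{\bullet'}$. By (T3) it defines a form on the face $t_e=1$. It satisfies (2.8), because $\omega$ is additive and $d+Q_\epsilon$ is a derivation of sewing. The values on different faces agree at the corners because sewing is associative. By (T1) they extend to a form $Y$, and $\nabla Y$ is relative. We now correct $Y$ by relative forms, in increasing $\theta$-degree.

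*Degree zero.* Add to $Y$ a relative form of top $dt$-degree such that $\int Yc_n=B_{n-1}$. Let $O$ be the part of $\nabla Y$ of $\theta$-degree zero. By (2.6), the induction hypothesis and (2.4),

$$
\int O\,c_n=[Q_\epsilon,B_{n-1}]+\sum B_i\circ B_j=0 .
$$

By (T2), the relative forms of $\theta$-degree zero that integrate to zero against all $c_n$ are an acyclic complex. Its tensor product with $\mathcal L(n)$ is also acyclic. Hence $O$ can be removed without changing $\int Yc_n$.

*Degree $r\ge1$.* Suppose that $\nabla Y$ starts with a term $O$ of $\theta$-degree $r$. This term is relative, is closed under $d+Q_\epsilon$, and has total degree one. By (T2) and the Künneth formula, its class has $dt$-degree $n-3$. Its coefficients in $H(\mathcal L(n))$ thus have

$$
\text{ghost number}\ \ \big[1-r-(n-3)\big]+(n-3)=1-r,\qquad \text{dimension}\ \ 4+2r .
$$

This cohomology vanishes by (2.5), so a relative form of $\theta$-degree $r$ removes $O$. The process ends at $r=n-3$. ∎

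Only the step $r=1$ has an obstruction group that is not excluded by ghost number. Supersymmetry is what makes that group vanish.

## 3 Double Copy of Maximal Super Yang-Mills

### 3.1 General Construction

Take a second copy $\widetilde{\mathcal K}$, with gaugini of either chirality and its own parameter $\tilde\epsilon$. Let $\mathcal V=\mathcal K\boxtimes\widetilde{\mathcal K}$ be the space of fields on a single spacetime with values in the tensor product of the component spaces. The product $f\boxtimes\tilde f$ of two local maps is the tensor product of their symbols at the same momenta.

The space $\mathcal V$ has an even, graded symmetric inner product of degree $-6$. It carries the operators

$$
\mathbb Q=Q_\epsilon\otimes1+1\otimes\widetilde Q_{\tilde\epsilon},\qquad b^-=b\otimes1-1\otimes\tilde b .
$$

They obey (2.3), and with $V=v+\tilde v$ we have

$$
\mathbb Q^2=V\cdot\partial,\qquad [\mathbb Q,b^-]=0,\qquad (b^-)^2=0 .\tag{3.1}
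$$

Let $\widetilde\Omega_n$ be the forms of the second copy with $\theta\to-\theta$. This reverses the signs of $\omega$ and $\iota_i$ in (2.8). The twists therefore cancel in the product $W_n=\Omega_n\boxtimes\widetilde\Omega_n$:

$$
(d+\mathbb Q)W_n=0,\qquad \iota_iW_n=b_i^-W_n,\qquad W_n\big|_{t_e=1}=W_{I\bullet}\circ W_{J\bullet'} .\tag{3.2}
$$

We define

$$
\mu_k=\int W_{k+1},\qquad \mathbb B_k=-b^-\mu_k,\qquad k\ge2 .\tag{3.3}
$$

These maps are local, and $\langle x_0,\mu_k(x_1,\dots,x_k)\rangle$ is graded symmetric in all its arguments.

With inputs in $\ker b^-$, the form $b^-\circ W_{k+1}$ is basic and closed under $d+\mathbb Q$. On a boundary face, (3.2) gives

$$
\iota_e\,\big(b^-\circ W'\circ W''\big)=-\,(b^-\circ W')\circ(b^-\circ W'') .
$$

Stokes' theorem (2.6) then yields, on $\ker b^-$,

$$
[\mathbb Q,\mathbb B_k]+\sum_{\substack{i+j=k+1\\ i,j\ge2}}\mathbb B_i\circ\mathbb B_j=0\qquad\text{for all }k\ge2 .\tag{3.4}
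$$

At $\epsilon=\tilde\epsilon=0$ these are the $L_\infty$ relations. The first bracket is

$$
\mathbb B_2=-b^-\big(m_2\boxtimes\tilde m_2+\rho_2\boxtimes\tilde m_2+m_2\boxtimes\tilde\rho_2+\cdots\big).
$$

Up to normalization and sign conventions, these terms are the two-bracket and the bilinear supersymmetry map of [11].

The construction uses only the equality of the two twists (2.7). It therefore also holds on a doubled spacetime with the strong constraint $p_i\cdot p_j=\tilde p_i\cdot\tilde p_j$, where each factor keeps its own Lorentz symmetry. In $D=4$ the momenta have no internal components, so each factor is separately $SU(4)$ invariant.

### 3.2 Double Copy of Global Supersymmetry

Let $\Phi\in\ker b^-$ have total degree two. We allow graded coefficients, so that $\Phi$ can include ghosts and antifields. Put

$$
\mu(\Phi)=\sum_{k\ge2}\frac1{k!}\mu_k(\Phi,\dots,\Phi),\qquad \mathbb E(\Phi)=\mathbb Q\Phi-b^-\mu(\Phi),
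$$

and let a prime denote the derivative with respect to $\Phi$. Equations (3.1) and (3.4) combine into

$$
\mathbb E'(\Phi)\,\mathbb E(\Phi)=V\cdot\partial\,\Phi .\tag{3.5}
$$

Expand $\mathbb E=\mathbb E_0+\mathbb E_1+\mathbb E_2+\cdots$ in powers of $(\epsilon,\tilde\epsilon)$. At order zero, (3.5) says that $\mathbb E_0(\Phi)=0$ is covariant under the gauge transformations $\delta\Phi=\mathbb E_0'(\Phi)\Lambda$. At order one it says that $\delta\Phi=\mathbb E_1(\Phi)$ is a symmetry. At order two it reads

$$
\mathbb E_1'\,\mathbb E_1=(\epsilon\gamma^\mu\epsilon+\tilde\epsilon\gamma^\mu\tilde\epsilon)\,\partial_\mu\Phi-\mathbb E_0'\,\mathbb E_2-\mathbb E_2'\,\mathbb E_0 .\tag{3.6}
$$

The last two terms are a gauge transformation and a field equation. Polarizing in the parameters gives the type II supersymmetry algebra, and in $D=4$ the $\mathcal N=8$ algebra, to all orders in fields.

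### 3.3 Action Principle

Let $\Psi\in\mathcal V$ be unconstrained and of total degree three, and set $\Phi=b^-\Psi$. We now verify that (1.1) is an action for the equations above. By (2.3), the operator $\mathbb Qb^-$ defines a symmetric quadratic form. The variation of the interactions is $\langle b^-\delta\Psi,\mu\rangle=-\langle\delta\Psi,b^-\mu\rangle$. Hence

$$
\delta S=\langle\delta\Psi,\mathbb E(\Phi)\rangle=-\langle\delta\Psi,b^-\mathbb G\rangle,\qquad \mathbb G=\mathbb Q\Psi+\mu(\Phi).\tag{3.7}
$$

For the physical fields, which are the components of degree three, the Euler-Lagrange equations are exactly $\mathbb E_0(\Phi)=0$.

To obtain the symmetries, apply (2.6) to the basic form $\langle\Phi,W_n(\Phi,\dots,\Phi)\rangle$. The operator $\mathbb Q$ contributes $-n\langle\mathbb Q\Phi,\mu_{n-1}\rangle$, and each splitting contributes $\langle\mu_{|I|},b^-\mu_{|J|}\rangle$. Dividing by $n!$ and summing over $n$ gives

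$$
\langle\mathbb Q\Phi,\mu(\Phi)\rangle=\tfrac12\langle\mu(\Phi),b^-\mu(\Phi)\rangle\qquad\text{for all }\Phi\in\ker b^- .\tag{3.8}
$$

Since $b^-\mathbb Q\Psi=-\mathbb Q\Phi$, all terms containing $\mu$ cancel in the master equation

$$
\langle\mathbb G,b^-\mathbb G\rangle=\langle\mathbb Q\Psi,b^-\mathbb Q\Psi\rangle=-\langle\Psi,V\cdot\partial\,\Phi\rangle .\tag{3.9}
$$

The right-hand side is quadratic in the supersymmetry parameters.

Insert a physical field plus a ghost $\Xi$ of degree two, and keep the terms of (3.9) that are linear in $\Xi$ or in $(\epsilon,\tilde\epsilon)$. By (3.7), they state that the physical action is invariant under

$$
\delta_\Xi\Psi=\mathbb Q_0\Xi+\mu_{(0)}'(\Phi)\,b^-\Xi,\qquad \delta_\epsilon\Psi=(\rho\otimes1+1\otimes\tilde\rho)\Psi+\mu_{(1)}(\Phi).\tag{3.10}
$$

Here the subscripts give the order in $(\epsilon,\tilde\epsilon)$. Up to sign, these induce the transformations of section 3.2 on $\Phi$. The action is also invariant under $\delta\Psi=b^-\Xi'$, which leaves $\Phi$ fixed.

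The integral (3.3) selects $\theta$-degree $n-3$, so the $n$-point vertex has dimension $8+2(n-3)=2n+2$. Every physical component of $\Phi$ has dimension at least two. Each vertex therefore has at most two derivatives.

## 4 Type II and $\mathcal N=8$ Supergravity

From now on $\epsilon=\tilde\epsilon=0$.

### 4.1 Spectrum

The constraint $b^-\Phi=0$ leaves the following fields.

- **NS-NS sector:** a tensor $e_{\mu\nu}$, two scalars and two auxiliary vectors.
- **NS-R sectors:** for each copy, a vector-spinor $\psi_\mu\in A\otimes\tilde\chi$ and a spinor $\varrho\in\Lambda\otimes\tilde{\mathcal E}$. The component $\varphi\otimes\tilde\chi$ equals $\widetilde{\mathsf D}\varrho$.
- **R-R sector:** an unconstrained bispinor $F\in\chi\otimes\tilde\chi$.

The free equations for the fermions and the bispinor are

$$
\widetilde{\mathsf D}\psi_\mu=\partial_\mu\varrho,\qquad \partial\cdot\psi=\widetilde{\mathsf D}\varrho,\qquad \mathsf DF=\widetilde{\mathsf D}F=0 .
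$$

Together with the NS-NS equations, these are the equations of [11, 12] with the auxiliary spinors eliminated. Those papers show that they describe linearized $\mathcal N=8$ and type II supergravity.

Outside the R-R sector, $\Psi$ contains nothing new. On the bosonic complex, the shift $\mathsf a:(\Lambda,A_\mu,E)\mapsto(\varphi,E_\mu,N)$ obeys $[b,\mathsf a]=1$. Whenever one factor is bosonic we thus have $[b^-,\mathsf a]=1$, using $-\tilde{\mathsf a}$ for the second factor. It follows that $\Psi=\mathsf a\Phi+b^-\mathsf a\Psi$. The second term drops out of $S$, and the kinetic term is $\frac12\langle\mathsf a\Phi,\mathbb Q\Phi\rangle$.

### 4.2 Field Equations in the Ramond-Ramond Sector

In this sector $\Psi=(C,\tilde C)$, with $C\in\mathcal E\otimes\tilde\chi$ and $\tilde C\in\chi\otimes\tilde{\mathcal E}$. We find

$$
F=b^-\Psi=\mathsf DC-\widetilde{\mathsf D}\tilde C,\qquad F'=\mathbb Q\Psi=\mathsf D\tilde C-\widetilde{\mathsf D}C ,\tag{4.1}
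$$

and the kinetic term is proportional to $\int F\cdot F'$.

To translate this into differential forms, combine $\chi$ and $\mathcal E$ into a Dirac spinor, with gamma matrices $\Gamma^\mu$ and chirality $\Gamma_*$. On Dirac bispinors define

$$
\Gamma_L^\mu=\Gamma^\mu\otimes1,\qquad \Gamma_R^\mu=(\Gamma_*\otimes\widetilde\Gamma_*)(1\otimes\widetilde\Gamma^\mu).
$$

These two sets anticommute and generate Clifford algebras of opposite sign. Hence $\frac12(\Gamma_L\mp\Gamma_R)^\mu$ act as exterior and interior multiplication, and bispinors become polyforms. The two operators are adjoint for the spinor pairing, which is therefore a multiple of the Hodge metric.

The pair $\mathbf C=(C,\tilde C)$ is an unconstrained polyform, even for type IIB and odd for type IIA. Equation (4.1) becomes $(F,F')=2\,d\mathbf C$, where $d$ is now the spacetime differential. The components $F$ and $F'$ are the two eigenparts under $\Gamma_*\otimes1$, which is the flat Hodge star up to degree-dependent signs. The kinetic term is thus proportional to the democratic expression [22]

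$$
\sum_k\int dC_k\wedge\star\,dC_k .
$$

The interactions involve only the self-dual half $F$. Since $F$ has dimension three, they are at most quadratic in it, and the quadratic terms contain no further derivatives.

The other half decouples. Let

$$
G=F'+\mu(\Phi)\big|_{\text{R-R}}
$$

be the R-R component of $\mathbb G$. By (3.7), the R-R field equations are

$$
\mathsf DG=\widetilde{\mathsf D}G=0 .\tag{4.2}
$$

So $G$ is a free field in the full interacting theory. It is also gauge invariant on shell. Indeed, varying (3.8) along an arbitrary R-R bispinor shows that the $\mathcal E\otimes\tilde{\mathcal E}$ component of $\mathbb Q\mu-\mu'\mathbb E$ vanishes. The part of this identity linear in a ghost states that $\delta_\Xi G$ is linear in $\mathbb E(\Phi)$.

Conversely, take any solution $\Phi$ of $\mathbb E_0(\Phi)=0$ and any solution $G$ of (4.2). Form the polyform $H=(F,\,G-\mu|_{\text{R-R}})$. Then

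$$
2\,dH=\big(\mathbb Q\Phi-b^-\mu\big)\big|_{\text{R-R}}+b^-G=0 .
$$

By the Poincaré lemma, $H=2\,d\mathbf C$ precisely when its spacetime zero-form part, which is a constant, vanishes. The potential $\mathbf C$ is then unique up to a closed form.

Solutions of the action therefore correspond to pairs $(\Phi,G)$, subject only to this condition on constants. There is no such constant for type IIB, one for type IIA and 32 in $D=4$.

The consistent truncation $G=0$ is the nonlinear self-duality relation. At the linear level it also sets these constants to zero in $F$. In $D=4$ they are the 16 complex mass parameters $M_{A\tilde B}$, which had to be discarded by hand in [11].

### 4.3 Tree Amplitudes and Enhancement of $R$-symmetry

Take plane waves $x_i\in\mathcal K$ of degree one with $Qx_i=bx_i=0$ and generic momenta, and similarly $\tilde x_i\in\widetilde{\mathcal K}$. Put $h=b/\Box$.

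We include propagators by extending the edge lengths to $[0,2]$. Wherever $t_e\ge1$, cut the edge and insert between the sewn forms the operator

$$
U_e=1-[d+Q,(t_e-1)h]=2-t_e-dt_e\,h .
$$

It commutes with $d+Q$ and with $b$. It pulls back to one at $t_e=1$ and to zero at $t_e=2$. By (2.9) we obtain a piecewise polynomial form $\widehat\Omega_n$ that obeys (2.8) and vanishes on the faces $t_e=2$. Evaluated on the $x_i$, it is a basic form of total degree $n-3$ annihilated by $d+\omega$.

Against a color factor, the integral over $t_e\in[1,2]$ produces the propagator $-h$. In the product of two copies it produces

$$
\int_1^2dt\,(2-t)\,(h+\tilde h)\,b^-=\frac{b+\tilde b}{2\Box}\,b^- .
$$

Since $\mathbb B_k=-b^-\mu_k$, this is the propagator $-(b+\tilde b)/2\Box$ acting on a bracket. The remaining integrals produce the vertices. The sums of tree diagrams of SYM and of (1.1) are therefore

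$$
\mathcal A_n=\int\widehat\Omega_n\,c_n,\qquad \mathcal M_n=\int\widehat\Omega_n\,\widehat{\widetilde\Omega}_n .\tag{4.3}
$$

Both integrals localize at the origin. Let $\alpha$ and $\beta$ be basic forms of total degree $n-3$, annihilated by $d+\omega$ and $d-\omega$ respectively, with $\alpha$ vanishing on the faces $t_e=2$. Let $\alpha^0$ and $\beta^0$ be their values at the origin, viewed as constant forms. Let $\alpha_T$ and $\beta_T$ be the coefficients of $\prod_e\theta_e$ in these on a trivalent tree $T$. We claim that

$$
\int\alpha\,\beta=\pm\sum_T\frac{\alpha_T\,\beta_T}{\prod_{e\in T}P_e^2},\tag{4.4}
$$

with a sign that depends only on $n$.

To prove this, note that $\omega\alpha^0=\omega\beta^0=0$ for degree reasons, and define

$$
\hat\beta=\prod_{e\in T}\Big(1-\frac{t_e}2+\frac{dt_e\,\iota_e}{2P_e^2}\Big)\beta^0 .
$$

Each factor equals $1+[d-\omega,\;t_e\iota_e/2P_e^2]$. It pulls back to one at $t_e=0$ and to zero at $t_e=2$. Thus $\hat\beta$ is a form, is annihilated by $d-\omega$, and vanishes on the outer faces.

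The forms $\beta-\hat\beta$ and $\alpha-\alpha^0$ are closed and vanish at the origin. By appendix A they are exact for $d-\omega$ and $d+\omega$ respectively. Using Stokes' theorem twice gives

$$
\int\alpha\beta=\int\alpha\hat\beta=\int\alpha^0\hat\beta .
$$

Only the term $\prod_e(dt_e\,\iota_e/2P_e^2)\,\beta^0$ contributes to the last integral, which proves (4.4).

Let $\nu_T$ be the coefficients of $\Omega_n(x_1,\dots,x_n)$ at the origin, with the sign in (4.4) absorbed. They are polynomial in the momenta, and they obey the Jacobi relations by (T2). Equation (4.3) becomes

$$
\mathcal A_n=\sum_T\frac{c_T\,\nu_T}{\prod_eP_e^2},\qquad \mathcal M_n=\pm\sum_T\frac{\nu_T\,\tilde\nu_T}{\prod_eP_e^2}.\tag{4.5}
$$

The $\nu_T$ are thus local color-kinematics dual numerators of SYM, whose existence was known from [23]. For any such numerators, the second sum is the tree amplitude of type II supergravity, or of $\mathcal N=8$ supergravity in $D=4$ [3–5, 23]. The overall signs are fixed by factorization, since $\mathcal M_n$ is a sum of Feynman diagrams. They can be absorbed in the normalization of the action and the fields.

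In $D=4$ it follows that the manifest $SU(4)\times SU(4)$ of (1.1) is enhanced to $SU(8)$ on all tree amplitudes. These amplitudes also obey the $E_{7(7)}$ soft theorems [2, 24]. In [11] the enhancement was shown for the free fields.

## 5 Conclusions and Outlook

We have constructed a local and gauge invariant action for the double copy of maximal SYM, to all orders and with all 32 supersymmetries. Once the forms $\Omega_n$ exist, gauge invariance, supersymmetry and the double copy formula for amplitudes all follow from Stokes' theorem on the space of trees.

The result extends directly to less supersymmetry. In $D=4$, the states invariant under $SU(2)$, $SU(3)$ or $SU(4)$ inside the $R$-symmetry group form pure $\mathcal N=2$, $1$ or $0$ SYM. The forms $\Omega_n$ restrict to these states. Restricting one factor in (1.1) gives actions for the double copies that describe $\mathcal N=6$, $5$ and $4$ supergravity.

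The following problems remain open.

- The forms $\Omega_n$ are obtained recursively, by solving linear equations at each order. A closed formula would allow one to resum the action and to compare it off shell with the standard formulation. This comparison is made for the derived type IIB equations in [13].
- Only $SU(4)\times SU(4)$ acts on the fields in $D=4$. An off-shell action of $SU(8)$ or $E_{7(7)}$ would require treating NS-NS and R-R potentials on the same footing.
- The construction is classical. An extension to loops would replace trees by metric graphs, where the vanishing statement (T2) is no longer available.

## A Cohomology of the Space of Trees

**Extension.** Compatible polynomial forms on the faces of a cube extend to the cube. To see this, interpolate linearly between one pair of opposite faces, subtract the result from the data, and repeat for the other pairs.

Now construct $\alpha_T$ by induction on the number of internal edges. The values at $t_e=0$ are supplied by $\alpha_{T/e}$, and those at $t_e=1$ are prescribed. This proves (T1).

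**Relative cohomology.** Filter the relative forms by the number of internal edges of the smallest tree on which they are nonzero. By the extension property, the graded pieces consist of forms on a cube with vanishing pullback to its whole boundary. Their cohomology lies in top degree. Integration over the cubes is therefore a quasi-isomorphism onto the cellular complex

$$
C^{r,q}=\bigoplus_{T\text{ with }q\text{ internal edges}}\mathcal F^r_{\rm basic}(T)\otimes\mathrm{or}(T),
$$

where $\mathrm{or}(T)$ is the orientation line of the cube.

Let $\delta_e\in\mathbb R^{\binom n2}$ have entries $\iota_e\eta_{ij}$. Modulo the vectors $\delta_i$ of the legs, the cones spanned by the $\delta_e$ of each tree form the tropical moduli space $M_{0,n}^{\rm trop}$. By definition, $\mathcal F^r_{\rm basic}(T)$ is its multi-cotangent space along the cone of $T$. Hence $C^{r,\bullet}$ computes the compactly supported tropical cohomology $H_c^{r,\bullet}$.

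We use two known results.

- The fan $M_{0,n}^{\rm trop}$ is isomorphic to the Bergman fan of the complete graph $K_{n-1}$, modulo its lineality space [25]. It is thus a tropical manifold of dimension $m=n-3$.
- On a tropical manifold of dimension $m$, integration gives isomorphisms $H^{r,q}\cong(H_c^{m-r,m-q})^*$ [16, Theorem 2].

A fan contracts conically to its origin. Therefore $H^{r,q}=0$ for $q>0$, and $H^{r,0}$ is the space of constant basic forms of degree $r$. It follows that $H_c^{r,q}=0$ for $q\ne m$, and that $H^{m,0}$ is dual to $H_c^{0,m}$. The dual of $H_c^{0,m}=C^{0,m}/dC^{0,m-1}$ consists of the families on trivalent trees that obey a three-term relation at each quartic vertex. This proves (T2).

**Cutting an edge.** The substitution in (T3) sends $\eta_{ij}$ to $\eta_{i\bullet}+\eta_{\bullet'j}$ when $i$ and $j$ lie on opposite sides, and to $\eta_{ij}$ otherwise. It is well defined and injective, because both algebras are determined by their restrictions to trivalent refinements.

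The target algebra is generated in degree one, and $(\iota_\bullet-\iota_{\bullet'})\eta_{i\bullet}=1$. The kernel of this derivation is therefore generated by its elements of degree one. These are spanned by the images just listed, which proves (T3).

**Forms vanishing at the origin.** Apply the same filtration to piecewise polynomial basic forms with $t_e\in[0,2]$ that vanish at the origin, imposing no condition at $t_e=2$. The graded pieces are forms on a cube of positive dimension with vanishing pullback to all faces $t_e=0$. Each is a tensor product of acyclic complexes on intervals. The whole complex is thus acyclic for $d$, and filtering by $\theta$-degree shows that it is acyclic for $d\pm\omega$.

## B Local Cohomology of Free Super Yang-Mills

We prove (2.5), working over $\mathbb C$ with $n\ge4$. The first step is a multilinear counterpart of the vanishing theorems for local BRST cohomology in [26].

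### Cohomology of $Q$

Set $\epsilon=0$. We claim that $H^g(\mathcal L(n),Q)=0$ for $g<0$, and that a class of ghost number zero vanishes if its on-shell amplitudes vanish.

We have $\mathcal L(n)=L^{\otimes n}/(\sum_ip_i)$. Here $L$ is the free $\mathbb C[p]$-module on the components of $\mathcal K$, with the differential given by (2.1).

Let $R=\mathbb C[p]/(p^2)$. Setting $\varphi$, $E_\mu$, $N$ and $p^2$ to zero maps the bosonic part of $L$ onto

$$
R\,E\longrightarrow R\,A_\mu\longrightarrow R\,\Lambda ,
$$

in ghost numbers $-1,0,1$. The kernel is acyclic, because the leading part of the differential maps $(\varphi,E_\mu,N)$ isomorphically to $p^2(\Lambda,A_\mu,E)$. The fermionic part is quasi-isomorphic to $\operatorname{coker}(\gamma\cdot p)$ in ghost number zero. This module is annihilated by $p^2$ and has projective dimension one. Hence $L$ is quasi-isomorphic to a complex $\bar L$ of maximal Cohen-Macaulay $R$-modules.

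Let $Z$ be defined by $p_i^2=0$ and $\sum_ip_i=0$, and consider its points with exactly $m$ nonzero momenta. If these momenta are not all collinear, their orthogonal hyperplanes together span $\mathbb C^{10}$. The stratum is then smooth of dimension $9m-10$. The collinear stratum has dimension $m+7$ for $m\ge2$.

It follows that $Z$ is a complete intersection of dimension $9n-10$, smooth in codimension one. It is therefore normal and, being a cone, irreducible. The same count shows that a prime $\mathfrak p$ at which exactly $k\ge1$ momenta vanish has height at least $k+1$.

The components of $\sum_ip_i$ form a regular sequence on all terms of $L^{\otimes n}$ and $\bar L^{\otimes n}$. So $\mathcal L(n)$ is quasi-isomorphic to $\bar L^{\otimes n}/(\sum_ip_i)$, a complex of maximal Cohen-Macaulay modules on $Z$.

Where $p_i\ne0$, the map $E\mapsto p_i\cdot A$ is split injective and can be cancelled. At $\mathfrak p$ the complex thus reduces to one that starts in ghost number $-k$. Its nonzero terms have depth equal to the height of $\mathfrak p$.

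We now use the acyclicity lemma [27]. It states that a complex $0\to M_k\to\dots\to M_0$ of finite modules over a Noetherian local ring is exact in positive degrees, provided that $\operatorname{depth}M_j\ge j$ and that each $H_j$ with $j>0$ is zero or has depth zero.

Suppose that there is cohomology in negative ghost number, and localize at a prime that is minimal in its support. The cohomology then has finite length, and the lemma gives a contradiction. This proves the first claim.

Next, at any nonzero prime $\mathfrak p$, the cokernel of $M_1\to M_0$ has depth at least $\operatorname{ht}\mathfrak p-k\ge1$. Its submodule $H^0$ is therefore torsion free. At generic points, $H^0$ is the space of multilinear functions of the physical polarizations. This proves the second claim.

### Supersymmetric Classes of Dimension Six

Let $f$ be a $Q$-cocycle of ghost number zero and dimension six such that $\rho f$ is $Q$-exact. We show that $f$ is exact. Its amplitudes obey the supersymmetry Ward identities. They have degree at most $6-n\le2$ in the momenta, and they vanish for $n>6$.

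First restrict the momenta to a nondegenerate four-dimensional subspace, with all $p_i\cdot p_j\ne0$. The states form the $\mathcal N=4$ multiplet. In on-shell superspace the supercharges are $q=\sum_i\lambda_i\xi_i$ and $\bar q=\sum_i\tilde\lambda_i\,\partial/\partial\xi_i$.

As in [28], invariance under $q$ gives a superamplitude $\delta^8(q)\,g(\xi_3,\dots,\xi_n)$. Invariance under $\bar q$ lets us translate $\xi_3$ and $\xi_4$ to zero in $g$. The superamplitude is therefore determined by its components with helicities $(-1,-1,+1,+1)$ on the first four legs.

Apply to such a component a double shift of the type used in [29]:

$$
\tilde\lambda_1\to\tilde\lambda_1+z\tilde\lambda_3,\quad \lambda_3\to\lambda_3-z\lambda_1,\quad \tilde\lambda_2\to\tilde\lambda_2+z\tilde\lambda_4,\quad \lambda_4\to\lambda_4-z\lambda_2 .
$$

The amplitude is polynomial in momenta and polarizations and independent of the reference spinors. It is therefore an entire function of $z$. Each of the four polarization vectors falls off as $1/z$, while the momenta contribute at most $z^2$. The amplitude tends to zero at infinity and so vanishes identically.

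For $n=4,5$, generic ten-dimensional momenta lie in such a subspace, so all amplitudes vanish. For $n=6$, the amplitude is a constant multilinear form in six polarization vectors. It vanishes whenever they are orthogonal to a nondegenerate four-dimensional subspace, which holds for six generic vectors. In every case $f$ is exact by the previous subsection.

### Cohomology of $Q_\epsilon$

Consider a $Q_\epsilon$-cocycle of ghost number $g\le0$, of dimension six if $g=0$. Its lowest term, of order $\epsilon^j$, has coefficients that are $Q$-closed and of ghost number $g-j$.

If $g-j<0$, these coefficients are exact by the first step. If $g=j=0$, the cocycle condition at order $\epsilon$ is the hypothesis of the second step, so they are again exact. Subtracting a coboundary raises $j$. The process ends because functionals with $n$ legs have ghost number at least $-2n$. This proves (2.5).

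## References

1. L. Brink, J. H. Schwarz and J. Scherk, Nucl. Phys. B121 (1977) 77.
2. E. Cremmer and B. Julia, Nucl. Phys. B159 (1979) 141.
3. H. Kawai, D. C. Lewellen and S.-H. H. Tye, Nucl. Phys. B269 (1986) 1.
4. Z. Bern, J. J. M. Carrasco and H. Johansson, arXiv:0805.3993.
5. Z. Bern, T. Dennen, Y.-t. Huang and M. Kiermaier, arXiv:1004.0693.
6. M. Reiterer, arXiv:1912.03110.
7. R. Bonezzi, C. Chiaffrino, F. Díaz-Jaramillo and O. Hohm, arXiv:2212.04513.
8. L. Borsten, B. Jurčo, H. Kim, T. Macrelli, C. Saemann and M. Wolf, arXiv:2007.13803.
9. L. Borsten, B. Jurčo, H. Kim, T. Macrelli, C. Saemann and M. Wolf, arXiv:2307.02563.
10. M. Ben-Shahar, F. Bonechi and M. Zabzine, arXiv:2506.09869.
11. R. Bonezzi, G. Casale and O. Hohm, *The double copy of maximal supersymmetry in D=4*, arXiv:2501.02058.
12. R. Bonezzi, G. Casale and O. Hohm, *The double copy of maximal supersymmetry in D=10*, arXiv:2508.11753.
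13. L. Borsten, M. Jalali Farahani, B. Jurčo, H. Kim, C. Saemann and M. Wolf, *Supergravity and its twists from the double copy*, arXiv:2612.41012.
14. B. Zwiebach, arXiv:hep-th/9206084.
15. J. M. Boardman and R. M. Vogt, Lecture Notes in Mathematics 347, Springer (1973).
16. P. Jell, K. Shaw and J. Smacka, *Superforms, tropical cohomology, and Poincaré duality*, arXiv:1512.07409.
17. S. Mizera, arXiv:1912.03397.
18. M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, arXiv:hep-th/9309140.
19. A. Sen, arXiv:1508.05387 and arXiv:1511.08220.
20. E. Witten, arXiv:hep-th/9610234.
21. C. Elliott, P. Safronov and B. R. Williams, arXiv:2002.10517.
22. E. Bergshoeff, R. Kallosh, T. Ortín, D. Roest and A. Van Proeyen, arXiv:hep-th/0103233.
23. C. R. Mafra, O. Schlotterer and S. Stieberger, arXiv:1104.5224.
24. N. Arkani-Hamed, F. Cachazo and J. Kaplan, arXiv:0808.1446.
25. F. Ardila and C. Klivans, arXiv:math/0311370; G. François and J. Rau, arXiv:1012.3260.
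26. G. Barnich, F. Brandt and M. Henneaux, arXiv:hep-th/9405109.
27. C. Peskine and L. Szpiro, Publ. Math. IHÉS 42 (1973) 47.
28. H. Elvang, D. Z. Freedman and M. Kiermaier, arXiv:0911.3169.
29. R. Britto, F. Cachazo, B. Feng and E. Witten, arXiv:hep-th/0501052.
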